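\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}[rem]{Example}

\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{Convex cores and convex hulls in CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Morse subgroups of CAT(0) groups, in particular quasiconvex
subgroups of CAT($-1$) groups, act cocompactly on convex subsets. We also show
that the closed convex hull of three points in a two-dimensional CAT(0) space
need not be compact.
\end{abstract}

\maketitle

\section{Introduction}
In a Hadamard manifold of pinched negative curvature the convex hull of a
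quasiconvex set lies within bounded distance of that set, by results of
Anderson \cite{An} and Bowditch \cite{Bo}. Hence a discrete group with
quasiconvex orbits has a \emph{cocompact core}, i.e. a non-empty closed convex
invariant subset with compact quotient. Haglund \cite{Ha} and Sageev and Wise
\cite{SW} found such cores for quasiconvex subgroups of hyperbolic groups acting
geometrically on CAT(0) cube complexes. Hruska and Ruane \cite{HR} found them
for vertex groups of suitable splittings. Without a lower curvature bound,
however, the theorem of Anderson and Bowditch fails (\cite{Anc}, \cite{HLS}).

One is led to the following question. Let a group act properly on a proper
CAT(0) space, with quasiconvex orbits. Must it have a cocompact core? In
particular, is a quasiconvex subgroup of a CAT($-1$) group again a CAT($-1$)
group? To our knowledge even the second question has been open. We show that
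the first has a negative answer in general (Example \ref{nocore}) and a positive
answer for Morse orbits. In a Gromov-hyperbolic space every quasiconvex set is
Morse, so the second question has a positive answer.

\begin{thm}\label{main}
Let $\Gamma$ act properly by isometries on a proper CAT(0) space $X$. If an
orbit of $\Gamma$ is Morse, then $\Gamma$ acts cocompactly on the closed convex
hull of this orbit.
\end{thm}

\begin{cor}\label{subgroups}
Let $G$ act geometrically on a CAT($\kappa$) space $X$, $\kappa\leq 0$. A
subgroup $H\subset G$ has a cocompact core, and so is a CAT($\kappa$) group, in
each of the following cases:
\begin{enumerate}
\item $H$ is a Morse subgroup of $G$;
\item $H$ has quasiconvex orbits, and $G$ is hyperbolic or hyperbolic relative
to virtually abelian subgroups.
\end{enumerate}
\end{cor}

For instance, peripheral subgroups are Morse (\cite{DS}). Thus the peripheral
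subgroups of any relatively hyperbolic CAT(0) group are CAT(0) groups.

\begin{rem}
The space in Example \ref{nocore} is not cocompact. We do not decide whether all
quasiconvex subgroups of all CAT(0) groups have cocompact cores.
\end{rem}

Theorem \ref{main} follows from a statement which involves neither a group nor
local compactness. It replaces the lower curvature bound of \cite{An} and
\cite{Bo} by a bound on the growth of the set itself.

\begin{prop}\label{hull}
Let $Q$ be a Morse subset of a CAT(0) space. Assume that there is a number $N$
such that
\begin{equation}\label{growth}
\#\bigl(Q\cap B_R(p)\bigr)\leq N^{R+1}\qquad\text{for all } p\in Q,\ R\geq 0 .
\end{equation}
Then the closed convex hull of $Q$ lies within bounded distance of $Q$. The
bound depends only on $N$ and on the Morse gauge of $Q$.
\end{prop}

Gromov asked in \cite[6.B$_1$(f)]{Gr} whether compact subsets of complete CAT(0)
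spaces have compact closed convex hulls; see also \cite{LP}. In the larger class
of spaces with a conical bicombing a counterexample was given in \cite{BKS}. We
know of no earlier one among CAT(0) spaces. The answer is negative already for
three points.

\begin{thm}\label{three}
There is a complete two-dimensional CAT(0) space containing three points whose
closed convex hull is not compact.
\end{thm}

Our approach to Theorem \ref{main} resembles an argument of Balser and Lytchak on
spherical buildings \cite[sect.\ 4, 5]{BL}. They observe that nothing can be cut
off from a smallest convex set, and deduce that points at extremal distance lie
inside geodesics. These geodesics are orthogonal to the segment realizing the
distance, and a second order comparison gives a contradiction. For the distance
to an orbit $Q$ the last step fails, because a point may have several nearest
points in $Q$. We therefore measure distance by the Poincar\'e series
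$\sum_{q\in Q}e^{-\beta d(y,q)}$. From distance $r$ a Morse set is seen under an
angle of order $1/r$. The competition between the points of $Q$ then contributes
a term of order $1/r^2$, while the convexity of balls contributes a term of
order $1/r$ with the opposite sign.

The space in Theorem \ref{three} is the cone over a graph. Passing to a midpoint
moves us by an angle $\theta$ and loses only about $\theta^2$ in the distance to
the tip. We iterate this with angles $\theta_j$ which are square summable but
not summable.

\section{Preliminaries}
\subsection{Notations}
We write $d$ for the metric, $B_r(x)$ for closed balls and $\conv(Q)$ for the
smallest closed convex set containing $Q$. An isometric action of $\Gamma$ is
\emph{proper} if the sets $\{g\in\Gamma : d(x,gx)\leq R\}$ are finite. It is
\emph{geometric} if it is proper and cocompact. A geodesic space with a
geometric action is proper, i.e. its closed balls are compact.

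\subsection{CAT(0) spaces}
All CAT(0) spaces are assumed to be complete, and $xy$ denotes the geodesic from
$x$ to $y$. The following facts can be found in \cite[ch.\ II.1--II.3]{BH}.

The nearest point projection to a closed convex set $B$ is $1$-Lipschitz. If $a$
is the projection of $x\notin B$, then $\angle_a(x,b)\geq\frac\pi2$ for all
$b\in B\setminus\{a\}$. If $\angle_a(x,b)\geq\frac\pi2$, then
$d(x,b)^2\geq d(x,a)^2+d(a,b)^2$.

Let $\gamma$ be a unit speed geodesic defined around $0$, let $y=\gamma(0)$ and
let $q\neq y$. Set $u=-\cos\angle_y(\gamma(t),q)$, where $t>0$. The function
$d(\gamma(t),q)^2-t^2$ is convex, and by the first variation formula its right
derivative at $0$ is $2u\,d(y,q)$. Hence, for $t$ of either sign,
\begin{equation}\label{support}
d(\gamma(t),q)^2\geq d(y,q)^2+2tu\,d(y,q)+t^2 .
\end{equation}

\subsection{Morse subsets}
A \emph{$(\lambda,c)$-quasigeodesic} is a map $\gamma$ from a compact interval
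to $X$, not necessarily continuous, with
\[
\lambda^{-1}|t-t'|-c\leq d(\gamma(t),\gamma(t'))\leq\lambda|t-t'|+c .
\]

\begin{defn}
A non-empty set $Q\subset X$ is \emph{Morse} with gauge $M$ if, for all
$\lambda$ and $c$, every $(\lambda,c)$-quasigeodesic with endpoints in $Q$ stays
within distance $M(\lambda,c)$ of $Q$. It is \emph{quasiconvex} if such a bound
holds for geodesics. A subgroup of a finitely generated group is Morse if it is
a Morse subset of the Cayley graph.
\end{defn}

The Morse property is invariant under quasi-isometries. Morse subsets of CAT(0)
spaces are strongly contracting, by \cite{Su} and \cite{Ca}. We need this in the
following form, and include a short proof.

\begin{lem}\label{contract}
Let $Q$ be a Morse subset of a CAT(0) space $X$. There is $C>0$, depending only
on the gauge, with the following property. If $y\in X$ and $p\in Q$ satisfy
$d(y,p)=d(y,Q)$, then $yq$ meets $B_C(p)$ for every $q\in Q$.
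\end{lem}

\begin{proof}
Let $z$ be the projection of $p$ to $yq$. Set $r=d(y,p)$ and $D=d(p,z)$. Then
$D\leq r$ and $d(y,z)\leq r$, and we may assume $D>0$. The path $pz\cup zq$ is a
$(2,0)$-quasigeodesic. So there is $z'\in Q$ with $d(z,z')\leq c:=M(2,0)+1$.

Let $a$ and $b$ be the projections of $p$ and $z$ to the ball $B_{r-D/4}(y)$.
Then $d(p,a)=D/4$, $d(z,b)\leq D/4$ and $D/2\leq d(a,b)\leq D$. The path
$pa\cup ab\cup bz$ has length at most $3D/2$. Its consecutive segments meet at
angles at least $\frac\pi2$, and its first and last segments are at least $D/2$
apart. Hence it is a $(3,0)$-quasigeodesic. Replacing its last point by $z'$ we
get a $(3,c)$-quasigeodesic through $a$ with endpoints in $Q$. Therefore
\[
M(3,c)\geq d(a,Q)\geq r-d(y,a)=D/4 ,
\]
and $C=4M(3,c)+1$ will do.
\end{proof}

\section{Convex hulls of finite sets}
\subsection{Cones over graphs}
Call a connected metric graph \emph{large} if each of its embedded loops has
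length at least $2\pi$. Let $L$ be a large graph in which every ball meets only
finitely many edges. Then $L$ is complete and CAT(1), and the Euclidean cone $X$
over $L$ is a complete two-dimensional CAT(0) space
(\cite[I.5.9, II.1.15, II.3.14]{BH}). Such cones were used for other purposes in
\cite{Ko}. We write $(v,t)$ for the point over $v\in L$ at distance $t$ from the
tip.

For a convex set $K\subset X$ and $v\in L$ let $\rho(v)$ be the supremum of all
$t$ with $(v,t)\in K$. If there is no such $t$, set $\rho(v)=0$.

\begin{lem}\label{chord}
Let $v\in L$ lie on an embedded arc of length $2\theta<\pi$ with endpoints $x$
and $y$. Then $\rho(v)\geq\cos\theta\cdot\min\{\rho(x),\rho(y)\}$.
\end{lem}

\begin{proof}
Since $L$ is large, the arc is a geodesic. The cone over it is a convex flat
sector of angle $2\theta$. For $t,t'>0$ the segment from $(x,t)$ to $(y,t')$
meets the ray over $v$. Along this segment the coordinate in the direction of
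the bisector is at least $\cos\theta\cdot\min\{t,t'\}$, hence so is the distance
to the tip.
\end{proof}

\subsection{The graph}
We first build a finite graph $L_0$. Take layers $W_0,\dots,W_n$, where
$n=2^{100}$ and each layer is a copy of $\mathbb Z/5$. Place $W_0$ in cyclic
order on a circle $S$ consisting of five edges of length $0.57\pi$. Set $s_k=2$
for even $k$ and $s_k=1$ for odd $k$. Join the vertex $i\in W_{k+1}$ to the
vertices $i$ and $i+s_k$ of $W_k$ by edges of length $0.475\pi$, which we call
vertical. All degrees in $L_0$ are at most $4$.

\begin{lem}
The graph $L_0$ is large.
\end{lem}

\begin{proof}
Two distinct vertices of $W_k$ have a common neighbor in $W_{k+1}$ only if they
differ by $\pm s_k$, and in $W_{k-1}$ only if they differ by $\pm s_{k-1}$. These
cases exclude each other, and in each of them the neighbor is unique. So there
is no embedded loop of four vertical edges.

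Every embedded loop contains an even number of vertical edges. If this number is
$0$ or at least $6$, the length is at least $2.85\pi$. If it is $4$, the loop
also contains an edge of $S$ and has length at least $2.47\pi$. If it is $2$,
the vertical edges connect two vertices of $W_0$ which differ by $\pm 2$, and the
length is at least $0.95\pi+1.14\pi>2\pi$.
\end{proof}

Next we attach further layers by the greedy method of Erd\H os and Sachs
\cite{ES}. Let $V_{100}$ be any set of $2^{100}$ vertices of $L_0$, and set
$\theta_j=10\pi/j$.

\begin{lem}\label{greedy}
One can add to $L_0$ disjoint sets $V_{101},V_{102},\dots$ of new vertices, with
$\#V_j=2^j$, and join each vertex of $V_{j+1}$ to two distinct vertices of $V_j$
by edges of length $\theta_j$, so that the resulting graph $L$ is large.
\end{lem}

\begin{proof}
We add the vertices one at a time, keeping the graph large and giving each
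vertex of $V_j$ at most $8$ neighbors in $V_{j+1}$. All degrees then remain at
most $12$.

Assume that $V_j$ is complete and $V_{j+1}$ is not. There are fewer than
$2^{j+2}$ edges between them. So more than $2^{j-1}$ vertices of $V_j$ have fewer
than $8$ neighbors in $V_{j+1}$. Call these vertices free and choose one of
them, $x$. All edges present have length at least $\theta_j$. Thus a vertex at
distance less than $2\pi$ from $x$ is reached by fewer than $j/5$ edges, and the
number of such vertices is at most
\[
2\cdot 12^{j/5}\leq 2^{1+4j/5}<2^{j-1}.
\]
Hence some free vertex $y$ has distance at least $2\pi$ from $x$ in the present
graph. Join a new vertex to $x$ and $y$. Each new embedded loop contains an old
path from $x$ to $y$, so the graph stays large.

Every embedded loop of $L$ appears at a finite stage, hence $L$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
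Let $L$ be given by Lemma \ref{greedy}. A path from $L_0$ to $V_J$ has length at
least $\sum_{j=100}^{J-1}\theta_j$, which tends to infinity with $J$. So every
ball in $L$ meets only finitely many edges, and we can choose vertices
$v_1,v_2,\dots$ in $\bigcup_jV_j$ with pairwise distances at least $\pi$.

Let $X$ be the cone over $L$. Choose $x_1,x_2,x_3\in S$ dividing $S$ into arcs
of length $0.95\pi$, and let $K$ be the closed convex hull of the three points
$(x_i,1)$. By Lemma \ref{chord} the function $\rho$ is positive on $S$, and then
successively on $W_1,\dots,W_n$. Let $\rho_0>0$ be its minimum on $V_{100}$. The
same lemma gives $\min_{V_{j+1}}\rho\geq\cos\theta_j\cdot\min_{V_j}\rho$.
Therefore on all sets $V_j$ we have
\[
\rho\geq\rho_\infty:=\rho_0\prod_{j\geq100}\cos\theta_j ,
\]
and $\rho_\infty>0$ because $\sum\theta_j^2<\infty$. Thus $K$ contains points
$(v_i,t_i)$ with $t_i\geq\rho_\infty/2$. Their pairwise distances are
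$t_i+t_k\geq\rho_\infty$, so $K$ is not compact.
\end{proof}

\section{Groups acting on a CAT(0) space}
\subsection{Removable sets}
The following notion and lemma adapt the removable points of
\cite[sect.\ 4]{BL}. In place of a small neighborhood we cut off a whole
sublevel set.

\begin{defn}
A relatively open subset $U$ of a closed convex set $Y$ is \emph{removable} if
$Y\setminus U$ is convex.
\end{defn}

\begin{lem}\label{remove}
Let $Z$ be a continuous function on a CAT(0) space, with $Z\geq a$ on a subset
$Q$. Assume that $Z<a$ somewhere on $\conv(Q)$. Then there are a geodesic
$\gamma$ and an inner point $y$ of $\gamma$ with $Z(y)=\min_\gamma Z<a$.
\end{lem}

\begin{proof}
Let $Y=\conv(Q)$ and $U=Y\cap\{Z<a\}$. The set $Y\setminus U$ is closed, contains
$Q$ and is smaller than $Y$. By minimality of $Y$ the set $U$ is not removable.
So some geodesic $\gamma$ with endpoints in $Y\setminus U$ meets $U$. Take for
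$y$ a minimum point of $Z$ on $\gamma$.
\end{proof}

\subsection{Quasiconvex orbits}
For orbits the growth condition is automatic.

\begin{lem}\label{orbit}
A quasiconvex orbit $Q=\Gamma x$ of a proper action satisfies \eqref{growth}.
\end{lem}

\begin{proof}
Let $m$ be the quasiconvexity constant and let $N=\#(Q\cap B_{2m+1}(x))$. If
$p,q\in Q$ and $d(p,q)\leq R$, divide $pq$ into $\lceil R\rceil$ pieces of length
at most $1$ and move the division points to nearest points of $Q$. This joins
$p$ to $q$ inside $Q$ by $\lceil R\rceil$ steps of length at most $2m+1$. There
are at most $N$ choices for each step.
\end{proof}

The same chains show that $\Gamma$ is finitely generated and that the orbit map
is a quasi-isometric embedding. Nevertheless, quasiconvexity alone does not give
a cocompact core.

\begin{ex}\label{nocore}
Let $(\mathbb H^2,g)$ be the Poincar\'e disc with center $o$. Let $\Gamma$ be
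generated by the reflections in three lines which cut off short arcs around the
third roots of unity. This group is discrete and convex cocompact. Its limit set
lies in the three arcs and meets each of them. Let $\Lambda$ be the union of all
lines with both ends in the limit set. It is closed and does not contain $o$,
but $o$ lies inside an ideal triangle with sides in $\Lambda$. Choose a smooth
$\Gamma$-invariant function $\varphi$ with $\varphi(o)\neq0$, supported in the
translates of a small closed disc disjoint from $\Lambda$. On
$\mathbb H^2\times(-1,\infty)$ consider the invariant metric
\[
e^{2f}g+ds^2,\qquad f=\varepsilon e^{-s}\varphi^2 .
\]

\emph{Curvature.} Let $e_1,e_2$ be an orthonormal frame of a level of $s$, and
let $\nabla$ and $\Delta$ refer to $g$. The levels are umbilic with principal
curvature $\partial_sf=-f$. Planes containing $\partial_s$ have curvature
$-f-f^2$, and the plane $e_1\wedge e_2$ has curvature
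$-e^{-2f}(1+\Delta f)-f^2$. By the Codazzi equation the only other entries of
the curvature operator are $\pm e_1(f)$ and $\pm e_2(f)$. So for small
$\varepsilon>0$ and horizontal $v$, the curvature form on
$\partial_s\wedge v+\tau\, e_1\wedge e_2$ is at most
\[
-f|v|^2-\tfrac12\tau^2+2|\tau|\,|v|\,|\nabla f| .
\]
This is non-positive, since
$|\nabla f|^2=4\varepsilon e^{-s}|\nabla\varphi|^2f\leq f/2$ for small
$\varepsilon$. The Hessian of $s$ is $-fe^{2f}g$, so $s$ is concave. Hence
$X=\{s\geq0\}$ is locally convex. By the Cartan--Hadamard theorem it is a proper
CAT(0) space, and $\Gamma$ acts properly on it.

\emph{The orbits are quasiconvex.} Near $\Lambda\times[0,\infty)$ the metric is a
product, so $\ell\times\{s\}$ is a geodesic of $X$ for each line
$\ell\subset\Lambda$. By hyperbolicity of $\mathbb H^2$, any two points of
$\Gamma o$ are uniformly close to one such line. By convexity of the metric of
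$X$, geodesics between points of $\Gamma o\times\{0\}$ stay uniformly close to
$\Lambda\times\{0\}$. On this set $\Gamma$ acts cocompactly.

\emph{There is no cocompact core.} On such a core $s$ would attain a maximum
$s_0$. As $s$ is concave, the set $T$ of maximum points would be closed, convex
and invariant. Then $T$ is also convex in the level $\{s=s_0\}$, a surface of
pinched negative curvature which is bi-Lipschitz to $\mathbb H^2$. Since $T$
contains an orbit, it contains $\Lambda\times\{s_0\}$. So it contains the ideal
triangle around $(o,s_0)$, and this point lies inside a geodesic of $X$ on which
$s$ is constant. This is impossible, since at $(o,s_0)$ the Hessian of $s$ is
negative on non-zero horizontal vectors.
\end{ex}

\section{The Proof of the Main Theorem}
Let $Q\subset X$ be as in Proposition \ref{hull} and let $C$ be given by Lemma
\ref{contract}. Define
\[
\beta=\log(2N),\qquad A=2N^2e^{2\beta C},\qquad
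Z(y)=\sum_{q\in Q}e^{-\beta d(y,q)} .
\]
By \eqref{growth} every $y\in X$ has a nearest point $p$ in $Q$, and
\[
\sum_{q\in Q}e^{-\beta d(p,q)}\leq\sum_{k\geq0}N^{k+2}(2N)^{-k}=2N^2 .
\]
Lemma \ref{contract} gives $d(y,q)\geq d(y,p)+d(p,q)-2C$ for all $q\in Q$.
Therefore
\begin{equation}\label{compare}
e^{-\beta d(y,Q)}\leq Z(y)\leq A\,e^{-\beta d(y,Q)} .
\end{equation}
In particular $Z$ is finite. It is continuous, since $\log Z$ is
$\beta$-Lipschitz.

The next lemma plays the role of the quadrangle argument in
\cite[L.\ 5.1]{BL}.

\begin{lem}\label{extremal}
Let $y$ be an inner point of a geodesic $\gamma$ with $Z(y)=\min_\gamma Z$. Then
$d(y,Q)\leq R_0:=\max\{8C,\,32A\beta C^2\}$.
\end{lem}

\begin{proof}
Set $r=d(y,Q)$, assume $r>8C$ and let $p\in Q$ be a nearest point to $y$.
Parametrize $\gamma$ by arclength with $\gamma(0)=y$. For $q\in Q$ put
$d_q=d(y,q)$ and $u_q=-\cos\angle_y(\gamma(t),q)$, where $t>0$.

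By Lemma \ref{contract} the geodesic $yq$ contains a point of $B_C(p)$. Angle
comparison gives $\angle_y(p,q)\leq\arcsin(C/r)\leq 2C/r$. Hence
\begin{equation}\label{spread}
|u_q-u_{q'}|\leq\angle_y(q,q')\leq 4C/r\qquad\text{for all }q,q'\in Q .
\end{equation}

Consider the Euclidean model functions
\[
h_q(t)=\sqrt{d_q^2+2tu_qd_q+t^2},\qquad
\bar Z(t)=\sum_{q\in Q}e^{-\beta h_q(t)} .
\]
For $|t|\leq r/2$ we have $h_q\geq d_q-r/2$, $|h_q'|\leq1$ and
$0\leq h_q''\leq 2/r$. So on this interval $\bar Z$ is of class $C^2$ and may be
differentiated twice term by term. By \eqref{support}, for small $|t|$,
\[
\bar Z(t)\geq Z(\gamma(t))\geq Z(y)=\bar Z(0).
\]
Thus $\bar Z'(0)=0$ and $\bar Z''(0)\geq0$.

The weights $w_q=e^{-\beta d_q}/Z(y)$ have sum $1$, and $w_p\geq1/A$ by
\eqref{compare}. Since $h_q'(0)=u_q$ and $h_q''(0)=(1-u_q^2)/d_q$, the two
conditions on $\bar Z$ read
\[
\sum_q w_qu_q=0,\qquad
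\beta\sum_q w_qu_q^2\geq\sum_q w_q\,\frac{1-u_q^2}{d_q} .
\]
The first one and \eqref{spread} give $|u_q|\leq4C/r\leq\frac12$ for all $q$, so
$\gamma$ is almost orthogonal to all geodesics $yq$. In the second one all terms
on the right are non-negative, and we keep only the term $q=p$. We obtain
\[
\frac{16\beta C^2}{r^2}\geq\frac1{2Ar},
\]
that is, $r\leq32A\beta C^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hull}]
Set $a=e^{-\beta R_0}$. On $Q$ we have $Z\geq1\geq a$. Assume that $Z<a$
somewhere on $\conv(Q)$, and take $\gamma$ and $y$ from Lemma \ref{remove}. By
\eqref{compare} we get $d(y,Q)>R_0$, which contradicts Lemma \ref{extremal}.

Hence $Z\geq a$ on $\conv(Q)$. By \eqref{compare} each point of $\conv(Q)$ has
distance at most $R_0+\beta^{-1}\log A$ from $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A Morse orbit $Q=\Gamma x$ is quasiconvex, so it satisfies \eqref{growth} by
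Lemma \ref{orbit}. By Proposition \ref{hull} the invariant set $Y=\conv(Q)$ is
covered by the translates of $Y\cap B_R(x)$ for some $R$. This intersection is
compact, because $X$ is proper.
\end{proof}

\begin{proof}[Proof of Corollary \ref{subgroups}]
The orbit map $G\to X$ is a quasi-isometry. So in case (1) the orbits of $H$ are
Morse and Theorem \ref{main} applies. It also applies in case (2) if $G$ is
hyperbolic.

Let now $G$ be hyperbolic relative to virtually abelian subgroups. We use the
following known results.
\begin{enumerate}
\item[(a)] A subgroup of $G$ is relatively quasiconvex if and only if it is
finitely generated and undistorted (\cite[Thm.\ 1.4, 1.5]{Hr}).
\item[(b)] Each relatively quasiconvex subgroup $H_0$ starts a chain
$H_0\subset\dots\subset H_k$ of relatively quasiconvex subgroups with two
properties. Each $H_{i+1}$ is an amalgamated product of $H_i$ and a virtually
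abelian group, and $H_k$ meets each conjugate of a peripheral subgroup in a
subgroup which is finite or of finite index (\cite[proof of Thm.\ 1.7]{MM}).
\item[(c)] A finitely generated undistorted subgroup with the last property is
Morse (\cite[Thm.\ 1.9]{Tr}).
\item[(d)] If a group acts geometrically on a CAT(0) space and splits as a
finite graph of groups whose edge groups have cocompact cores, then its vertex
groups have cocompact cores (the Convex Splitting Theorem of \cite{HR}).
\end{enumerate}
As noted after Lemma \ref{orbit}, the group $H$ is finitely generated and
undistorted. By (a) we can apply (b) to $H_0=H$. By (a), (c) and case (1), the
group $H_k$ has a cocompact core.

Assume that $H_{i+1}$ has a cocompact core $Y$. The edge group of its splitting
is finitely generated and virtually abelian, so it acts cocompactly on a flat in
$Y$ (\cite[II.7.2]{BH}). By (d) the group $H_i$ has a cocompact core in $Y$.
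After $k$ steps we arrive at $H$.
\end{proof}

\end{document}
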